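\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{\textsc{Universality of the Bramson correction for nonlocal invasion models without comparison principle}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We locate, up to a bounded error, the invasion front of a general renewal equation of KPP type in $\R^d$. Neither a comparison principle nor a regularizing effect is assumed, and the kernel may be asymmetric. Crowding may reduce reproduction in an arbitrary way, provided that the population stays bounded and that the influence of distant individuals satisfies a second moment condition. We prove that the front in the direction $e$ is at
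$c^*(e)t-\frac{d+2}{2\rho^*(e)}\log t+O(1)$, where $c^*(e)$ and $\rho^*(e)$ are the linear speed and decay rate. We also determine the leading edge of the solution up to constant factors. For this class of models, this proves the universality of the logarithmic delay predicted by Ebert and van Saarloos. The proof uses an explicit supersolution and an explicit compactly supported subsolution. Examples include the doubly nonlocal Fisher-KPP equation, non-cooperative KPP systems and epidemics with waning immunity.

\vspace{0.2in}
\noindent\textbf{Key words}. Bramson correction; renewal equation; nonlocal competition; asymmetric kernel; pulled front.

\vspace{0.1in}
\noindent\textbf{2020 Mathematics Subject Classification}. 35K57; 35B40; 45G10; 45M05; 92D25.
\end{abstract}

\section{Introduction}

This paper concerns the position of the invasion front for the renewal equation
\begin{equation}\label{Pb}
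b(t,x)=b_0(t,x)+\int_{(0,\infty)\times\R^d}\theta(t,x,a,y)\,b(t-a,x-y)\,B(\dd a,\dd y),\qquad t\ge0,\ x\in\R^d,
\end{equation}
with $b=0$ for $t<0$. Here $b$ is a birth rate and $b_0$ is the contribution of a localized initial population. The measure $B$ counts the offspring produced at age $a$ and displacement $y$ in an empty environment. The factor $\theta\in(0,1]$ is the reduction caused by crowding, and it may depend in any way on the past of $b$. By Duhamel's formula, many local and nonlocal equations and systems of Fisher-KPP type take this form.

For the equation $u_t=\Delta u+u(1-u)$, compactly supported data spread with speed $2$, see \cite{AW}. The front lags behind $2t$ by a logarithmic term. Bramson \cite{Bramson} for $d=1$ and G\"artner \cite{Gartner} for all $d$ proved that it is located at
$$
|x|=2t-\frac{d+2}{2}\log t+O(1).
$$
A PDE proof for $d=1$ was given in \cite{HNRR}.

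When $\theta=1$, the function $e^{H(\lambda)t-\lambda\cdot x}$ solves the homogeneous version of \eqref{Pb} if
$$
\int e^{-H(\lambda)a+\lambda\cdot y}B(\dd a,\dd y)=1 .
$$
The linear speed $c^*(e)$ in the direction $e$ is the minimum of $H(\rho e)/\rho$ over $\rho>0$, and we write $\rho^*(e)$ for the minimizer. Diekmann \cite{Diekmann} and Thieme \cite{Thieme} showed that this is the spreading speed of monotone integral equations, see also \cite{BMD}. Using formal matched asymptotics, Ebert and van Saarloos \cite{EvS} predicted that in one dimension the delay $\frac{3}{2\rho^*}\log t$ is universal for pulled fronts. It should not depend on the nonlinearity, and it should hold for systems and for equations with spatial or memory kernels.

The known cases of this prediction fall into three groups. The first relies on a comparison principle or on a branching process. It includes branching random walks \cite{Aidekon,BZ}, nonlocal dispersal on the line \cite{Graham,Roquejoffre} and the lattice equation \cite{BFRZ}. The closest result to \eqref{Pb} in this group is the recent one of Faye, Roquejoffre and Zhang \cite{FRZ}, for a one-dimensional age-structured model with an even, compactly supported kernel. The second group dispenses with comparison but uses the Laplacian, through Brownian estimates or a Harnack inequality. It includes the work of Penington \cite{Penington} and of Bouin, Henderson and Ryzhik \cite{BHR} on the one-dimensional equation with nonlocal competition, and \cite{BHRtoads} on the cane toads equation. In the third, Avery and Scheel \cite{AS} treat parabolic equations of higher order, assuming that a spectrally stable critical front exists and that the datum is close to a cut-off of it.

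To our knowledge, the problem has remained open when comparison and regularity both fail. For instance, for the equation with nonlocal dispersal and nonlocal competition, even the spreading speed is obtained in \cite{FKT} under an inequality between the kernels that restores the comparison principle.

\vspace{1ex}

Our main result, Theorem~\ref{thm:main}, proves the prediction for bounded solutions of \eqref{Pb} in every dimension. Let $H^*$ be the Legendre transform of $H$, and set
$$
z=tH^*(x/t)+\frac{d+2}{2}\log t .
$$
We show that $b(t,x)$ is comparable to $ze^{-z}$ for $K\le z\le\sqrt t$, where $K$ is a constant. It follows that, for small $\delta>0$,
$$
\sup\{x\cdot e:\ b(t,x)\ge\delta\}=c^*(e)t-\frac{d+2}{2\rho^*(e)}\log t+O(1).
$$
The only quantitative hypothesis on $\theta$ is an integral condition. For competition through a convolution, it says that the competition kernel has a finite second moment. By \cite{BHR}, no moment of lower order suffices.

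The starting point of the proof is an idea of Jin and Zhou \cite{JZ}. For a nonlocal equation on the line, they attach to each exponent $\lambda$ a compactly supported subsolution whose center moves with mean velocity close to $H'(\lambda)$. Each point of the spreading interval is then covered by the subsolution centered there, and no regularity of the solution is needed. We apply this selection rule at the edge of the spreading set. At $(t,x)$ we use the exponent for which $\nabla H(\lambda)=x/t$. The selected exponentials fit together into their envelope $e^{-tH^*(x/t)}$, which is the exponential factor of the classical saddle point approximation \cite{Daniels}. On functions of the form $e^{-z}G(t,z)$, the integral operator in \eqref{Pb} reduces to a one-dimensional parabolic operator that annihilates $G=z$. One corrector $S$ then gives both a supersolution, with $G=z+S$, and a subsolution supported in a thin shell around the front.

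The upper estimate uses only $\theta\le1$ and the boundedness of $b$. It shows that crowding is weak in the shell, and this is all that the subsolution needs. The use of a linear problem in a logarithmically shifted frame comes from \cite{Bramson,HNRR}, and lower order correctors of a similar kind appear in \cite{NRR}. Estimating the competition term by means of an upper bound on the solution is also a step in \cite{Penington}.

Section~\ref{sec2} contains the assumptions and the theorem, and Section~\ref{sec:pre} the auxiliary lemmas. The theorem is proved in Section~\ref{sec:proof}. In Section~\ref{sec:ex} we apply it to three models without comparison principle.

\section{Assumptions and main results}\label{sec2}

Throughout the paper,
$$
k:=\frac{d+2}{2},\qquad w=w(a,y):=1+a+|y|,\qquad (B*\psi)(t,x):=\int\psi(t-a,x-y)B(\dd a,\dd y).
$$
The letters $c$ and $C$ denote positive constants that may change from line to line. We begin with the kernel.

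\begin{assumption}\label{ass:B}
$B$ is a nonnegative Borel measure on $(0,\infty)\times\R^d$ with a nonzero absolutely continuous part. Set
$$
\mathcal L(s,\lambda):=\int e^{-sa+\lambda\cdot y}B(\dd a,\dd y).
$$
There are an open convex set $\mathcal I\ni0$ and a function $H:\mathcal I\to\R$, with $H(0)>0$, such that for every $\lambda\in\mathcal I$ we have $\mathcal L(H(\lambda),\lambda)=1$ and $\mathcal L$ is finite near $(H(\lambda),\lambda)$. For every unit vector $e$, the infimum
\begin{equation}\label{eq:speed}
c^*(e):=\inf\Big\{\frac{H(\rho e)}{\rho}:\ \rho>0,\ \rho e\in\mathcal I\Big\}
\end{equation}
is attained.
\end{assumption}

For $\lambda\in\mathcal I$, let $\E_\lambda$ be the expectation under the probability measure
$$
P_\lambda(\dd a,\dd y):=e^{-H(\lambda)a+\lambda\cdot y}B(\dd a,\dd y).
$$
The spreading set is $W:=\{v:\ v\cdot e\le c^*(e)\text{ for all unit vectors }e\}$. It need not contain the origin. The next proposition collects standard facts about these objects.

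\begin{proposition}\label{prop:H}
Let Assumption~\ref{ass:B} hold.
\begin{itemize}
\item[(i)] $H$ is smooth and $D^2H$ is positive definite. With $\xi:=y-a\nabla H(\lambda)$,
\begin{equation}\label{eq:moments}
\E_\lambda[\xi]=0,\qquad \E_\lambda[\xi\otimes\xi]=\E_\lambda[a]\,D^2H(\lambda).
\end{equation}
\item[(ii)] The minimizer $\rho^*(e)$ in \eqref{eq:speed} is unique and continuous in $e$. On the compact set $\Sigma:=\{\rho^*(e)e:|e|=1\}$ one has $\lambda\cdot\nabla H(\lambda)=H(\lambda)$.
\item[(iii)] Let $\Lambda\subset\mathcal I$ be a compact convex set whose interior contains $\Sigma\cup\{0\}$, and set
\begin{equation}\label{eq:I}
I(t,x):=\max_{\lambda\in\Lambda}\{\lambda\cdot x-H(\lambda)t\}.
\end{equation}
Then $I$ is Lipschitz continuous, $I(1,\cdot)$ is coercive, and $\{I(1,\cdot)=0\}=\nabla H(\Sigma)=\partial W$.
\item[(iv)] $\nabla H$ has a smooth inverse $\lambda(\cdot)$ on the open set $\mathcal V:=\nabla H(\operatorname{Int}\Lambda)$. The function $H^*(v):=\lambda(v)\cdot v-H(\lambda(v))$ satisfies $\nabla H^*(v)=\lambda(v)$ and $D^2H^*(v)=D^2H(\lambda(v))^{-1}$. If $t>0$ and $x/t\in\mathcal V$, then $I(t,x)=tH^*(x/t)$.
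\end{itemize}
\end{proposition}

We fix such a set $\Lambda$ and define
\begin{equation}\label{eq:Z}
Z(t,x):=I(t,x)+k\log t,\qquad t>0.
\end{equation}
In the results below $\theta$ is treated as a given function. The way in which it depends on $b$ matters only through the next two assumptions.

\begin{assumption}\label{ass:b}
The functions $b$, $b_0$ and $\theta$ are nonnegative and Borel, $b=b_0=0$ for $t<0$, and \eqref{Pb} holds at every point. Moreover:
\begin{itemize}
\item[(a)] $\theta\le1$, and $\theta$ has a positive lower bound on every bounded set;
\item[(b)] $b\le M$ for some constant $M$;
\item[(c)] $b_0$ is not almost everywhere zero, and $b_0(t,x)\le Me^{-\eta t-I(t,x)}$ for some $\eta>0$.
\end{itemize}
\end{assumption}

The upper bound in (c) holds, for a suitable $M$, if $b_0$ is bounded and compactly supported. We call a function $\omega:[0,\infty)\to[0,\infty)$ \emph{admissible} if it is nonincreasing and
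\begin{equation}\label{eq:dini}
\int_0^\infty R\,\omega(R)\,\dd R<\infty .
\end{equation}
The last assumption says that crowding is weak where the nearby population is small.

\begin{assumption}\label{ass:crowd}
There are $m\ge0$ and an admissible $\omega$ such that
\begin{equation}\label{eq:crowd}
1-\theta(t,x,a,y)\le w^m\omega(R)\qquad\text{for all }(a,y)
\end{equation}
whenever $1\le R\le t$ and
\begin{equation}\label{eq:small}
b(s,x')\le e^{-R}\qquad\text{for } t-R\le s\le t,\ |x'-x|\le R.
\end{equation}
If $c^*(e)>0$ for every $e$, we require \eqref{eq:crowd} only when, in addition to \eqref{eq:small},
\begin{equation}\label{eq:small2}
\int_0^tb(s,x')\,\dd s\le e^{-R}\qquad\text{for }|x'-x|\le R .
\end{equation}
\end{assumption}

The version with \eqref{eq:small2} allows a permanent effect on the environment, such as lifelong immunity.

\begin{theorem}\label{thm:main}
Let Assumptions~\ref{ass:B}, \ref{ass:b} and~\ref{ass:crowd} hold. There are constants $C,K,\delta_0>0$ with the following properties, where $z=Z(t,x)$.
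\begin{itemize}
\item[(i)] For $t\ge1$,
\begin{equation}\label{eq:upper}
b(t,x)\le Ce^{-z/2}\quad\text{for all }x,\qquad b(t,x)\le Cze^{-z}\quad\text{if }1\le z\le\sqrt t .
\end{equation}
\item[(ii)] If $K\le z\le\sqrt t$, then
\begin{equation}\label{eq:lower}
b(t,x)\ge C^{-1}ze^{-z}.
\end{equation}
\item[(iii)] For every $\delta\in(0,\delta_0]$, uniformly in the unit vector $e$,
\begin{equation}\label{eq:front}
\sup\{x\cdot e:\ b(t,x)\ge\delta\}=c^*(e)t-\frac{d+2}{2\rho^*(e)}\log t+O(1)\qquad\text{as }t\to\infty.
\end{equation}
\end{itemize}
Part (i) does not require Assumption~\ref{ass:crowd}.
\end{theorem}

\begin{remark}
The exponent in \eqref{eq:dini} is optimal. For $u_t=u_{xx}+u(1-\phi*u)$ with $\phi(y)$ of order $|y|^{-r}$ at infinity, Assumption~\ref{ass:crowd} holds if $r>3$, see Example~\ref{ex:system}. For $1<r<3$ the delay is a power of $t$, see \cite{BHR}. Boundedness cannot be omitted either: for $u_t=\Delta u+u$ the coefficient of $\log t$ is $d/2$. The attainment of the infimum in \eqref{eq:speed} corresponds to Case~(i) in the classification of \cite{JZ}. Without it, other corrections can occur \cite{Graham}.
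\end{remark}

\begin{remark}
The theorem describes the front and the region ahead of it. It makes no claim about the region behind the front, where the assumptions allow extinction, oscillations or patterns. It also does not address convergence of the profile or the further terms predicted in \cite{EvS}.
\end{remark}

\section{Preliminaries}\label{sec:pre}

\subsection{Linear comparison and positivity}

By Assumption~\ref{ass:B} and the compactness of $\Lambda$, there is $\varepsilon_0>0$ such that
\begin{equation}\label{eq:unif}
\sup_{\lambda\in\Lambda}\E_\lambda[e^{\varepsilon_0w}]<\infty,\qquad \inf_{\lambda\in\Lambda}\E_\lambda[\min\{a,1\}]>0 .
\end{equation}
All comparisons in this paper rest on the following linear statement.

\begin{lemma}\label{lem:comp}
Let $\psi$ be a Borel function on $\R\times\R^d$ that is nonpositive for $t<0$ and bounded above on $\{t\le T\}$ for every $T$. If $\psi\le B*\psi_+$ at every point where $\psi>0$, then $\psi\le0$.
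\end{lemma}

\begin{proof}
Take $s>H(0)$, so that $\mathcal L(s,0)<1$. The number $m_T:=\sup_{t\le T,\,x}e^{-st}\psi_+(t,x)$ is finite and satisfies $m_T\le\mathcal L(s,0)m_T$. Hence $m_T=0$.
\end{proof}

\begin{lemma}\label{lem:crude}
Under Assumptions~\ref{ass:B} and~\ref{ass:b}, we have $b(t,x)\le C(1+t)e^{-I(t,x)}$ for $t\ge0$.
\end{lemma}

\begin{proof}
For $\lambda\in\Lambda$, let $\varphi:=(1+t)e^{H(\lambda)t-\lambda\cdot x}\mathbf1_{\{t\ge0\}}$. For $t\ge0$ we have
$$(1+t-a)\mathbf1_{\{a\le t\}}\le1+t-\min\{a,1\},$$
and therefore
$$
\varphi-B*\varphi\ge\E_\lambda[\min\{a,1\}]\,e^{H(\lambda)t-\lambda\cdot x}.
$$
By \eqref{eq:unif}, $C(\varphi-B*\varphi)\ge b_0$ with $C$ independent of $\lambda$. Apply Lemma~\ref{lem:comp} to $b-C\varphi$ and minimize over $\lambda$.
\end{proof}

To start the subsolution we need $b$ to be positive near the cone over $\partial W$. The first step of the proof adapts \cite[Lemma~3.3]{JZ}.

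\begin{lemma}\label{lem:pos}
Under Assumptions~\ref{ass:B} and~\ref{ass:b}, there are $T_0,\varepsilon>0$ such that $b$ has a positive lower bound on every compact subset of $\{t\ge T_0,\ \operatorname{dist}(x/t,\partial W)\le\varepsilon\}$.
\end{lemma}

\begin{proof}
Let $\mathcal P\subset\R^{1+d}$ be the open set of points near which $b$ has a positive lower bound. Choose bounded, compactly supported functions $f,b_1\ge0$, not almost everywhere zero, with $f\,\dd a\,\dd y\le B$ and $b_1\le b_0$. Iterating \eqref{Pb} and using Assumption~\ref{ass:b}(a), we get $b\ge c\,f^{*2j}*b_1$ on any bounded set, where $c$ depends on $j$ and on the set. The function $f*f$ is continuous and positive on a ball of some radius $r_0$. So $f^{*2j}*b_1$ is continuous and positive on a ball of radius $jr_0$. Thus $\mathcal P$ contains arbitrarily large balls. Equation \eqref{Pb} also gives
$$
\mathcal P+\operatorname{supp}B\subset\mathcal P .
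$$

If $v\in\partial W$, then $v=\nabla H(\lambda)$ with $\lambda\in\Sigma$. By \eqref{eq:moments}, $(1,v)$ is a positive multiple of the mean of $P_\lambda$. Since $P_\lambda$ is not carried by a hyperplane, $(1,v)$ is interior to the convex cone generated by $\operatorname{supp}B$. By compactness, finitely many points $p_1,\dots,p_J\in\operatorname{supp}B$ generate a convex cone $\mathcal C$ whose interior contains $\{1\}\times\partial W$.

Take a ball in $\mathcal P$ with center $p$ and radius larger than $\sum|p_i|$. For $\alpha_i\ge0$,
$$
p+\sum\alpha_ip_i=\Big(p+\sum(\alpha_i-\lfloor\alpha_i\rfloor)p_i\Big)+\sum\lfloor\alpha_i\rfloor p_i\in\mathcal P .
$$
Hence $p+\mathcal C\subset\mathcal P$. This set contains the set in the statement if $T_0$ is large and $\varepsilon$ is small.
\end{proof}

\subsection{The speed formula and the corrector}

\begin{proof}[Proof of Proposition~\ref{prop:H}]
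The function $\mathcal L$ is smooth in the interior of the set where it is finite, and $\partial_s\mathcal L<0$ there. So $H$ is smooth by the implicit function theorem. Differentiating $\mathcal L(H(\lambda),\lambda)=1$ twice gives \eqref{eq:moments}. The matrix $\E_\lambda[\xi\otimes\xi]$ is positive definite because $B$ has an absolutely continuous part. This proves (i).

A minimizer in \eqref{eq:speed} is a zero of $\rho\mapsto\rho e\cdot\nabla H(\rho e)-H(\rho e)$. This function has the positive derivative $\rho\,e\cdot D^2H(\rho e)e$. So the zero is unique and continuous in $e$, which proves (ii). Part (iv) follows from the strict convexity of $H$ and the inverse function theorem.

In (iii), $I$ is Lipschitz because $\Lambda$ is compact, and $I(1,\cdot)$ is coercive because $0\in\operatorname{Int}\Lambda$. Since $\Sigma\subset\Lambda$ and $H(0)>0$, we have $W=\{I(1,\cdot)\le0\}$. The convex function $I(1,\cdot)$ equals $-H(0)<0$ at $\nabla H(0)$, so its zero set is $\partial W$. Suppose $I(1,v)=0$. The maximum in \eqref{eq:I} is attained at some $\rho e\ne0$, and
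$$c^*(e)\le H(\rho e)/\rho=v\cdot e\le c^*(e).$$
Thus $\rho e\in\Sigma\subset\operatorname{Int}\Lambda$ and $v=\nabla H(\rho e)$. Conversely, $I(1,\cdot)$ vanishes on $\nabla H(\Sigma)$ by (ii) and (iv).
\end{proof}

Fix a compact neighborhood $\mathcal N$ of $\partial W$ contained in $\mathcal V\setminus\{\nabla H(0)\}$. For $v\in\mathcal N$ and $\lambda=\lambda(v)$, the number
\begin{equation}\label{eq:nu}
\nu:=\tfrac12\,\lambda\cdot D^2H(\lambda)\lambda
\end{equation}
lies in a fixed interval $[\nu_0,\nu_1]\subset(0,\infty)$. The reduced operator is
\begin{equation}\label{eq:M}
\cM_\nu G:=G_t+\frac{zG_z-G}{t}-\nu G_{zz}.
\end{equation}
It annihilates $G=z$. We now construct a strict supersolution that is small compared with $z$ for $1\ll z\le\sqrt t$.

Let $\omega$ be admissible. For $z>0$ define
$$
q(z):=\int_1^\infty\frac{s^{1/2}}{(z+s)^{3/2}}\Big(s\,\omega(s/2)+s^{-2}\Big)\dd s,\qquad
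S_0(z):=\int_0^z\int_\zeta^\infty q(\zeta')\,\dd\zeta'\,\dd\zeta .
$$
Since $\int_0^\infty s^{1/2}(z+s)^{-3/2}\dd z=2$, the function $q$ is integrable by \eqref{eq:dini}. It is smooth and positive, and
\begin{equation}\label{eq:q}
0\le-q'\le\frac{3q}{2z},\qquad 0\le q''\le\frac{4q}{z^2},\qquad z\,\omega(z)\le3^{3/2}q(z)\quad(z\ge1).
\end{equation}
The last inequality is obtained by restricting the integral to $z\le s\le2z$. In particular, $q$ is nonincreasing and $z^{3/2}q$ is nondecreasing. Also $zq(z)$, $S_0'(z)$ and $S_0(z)/z$ tend to $0$ as $z\to\infty$.

Set $n:=10(k+1)$. For $t\ge1$ and $z>0$ we write
$$
r:=\frac{z}{\sqrt t},\qquad N:=1+r^n,\qquad D:=q(z)+r^nq(\sqrt t).
$$
Considering $r\le1$ and $r\ge1$ separately gives $Nq(\sqrt t)\le2D$. Hence
\begin{equation}\label{eq:D}
D\ge c\,t^{-3/4}N,\qquad D\ge c\,z^{-3/2}\qquad(t,z\ge1).
\end{equation}

\begin{lemma}\label{lem:S}
There are $A,c_1>0$ such that
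\begin{equation}\label{eq:S}
S(t,z):=S_0(z)-AzS_0'(\sqrt t)+S_1(t,z),\qquad S_1(t,z):=tq(\sqrt t)\,r^n,
\end{equation}
has the following properties for $t,z\ge1$.
\begin{itemize}
\item[(i)] $\cM_\nu S\ge c_1D$ for all $\nu\in[\nu_0,\nu_1]$.
\item[(ii)] We have
\begin{equation}\label{eq:der}
|S|+t|S_t|+t^2|S_{tt}|\le CzN,\quad |S_z|+t|S_{tz}|\le CN,\quad |S_{zz}|+z|S_{zzz}|\le CD .
\end{equation}
\item[(iii)] $|S|\le Cz^n$, and $S/z\to0$ as $z\to\infty$, uniformly in $t\ge z^2$.
\item[(iv)] If $z\ge t^{3/5}$, then $S_1\ge ct^{k+1}$ and $S_1\ge ctz$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $z^{3/2}q$ is nondecreasing,
$$S_0-zS_0'=\int_0^z\zeta q(\zeta)\dd\zeta\le2z^2q(z).$$
Thus $\cM_\nu S_0\ge(\nu-2r^2)q(z)$. If $r\le\sqrt{\nu_0}/2$, this is at least $\nu_0q(z)/2$. Otherwise $q(z)\le Cq(\sqrt t)$. In both cases,
$$
\cM_\nu S_0\ge\frac{\nu_0}{2}q(z)-Cr^2q(\sqrt t).
$$
The function $h(t):=tq(\sqrt t)$ is increasing by \eqref{eq:q}, and so
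$$
\cM_\nu S_1=q(\sqrt t)\Big[\Big(\frac{th'}{h}+\frac n2-1\Big)r^n-\nu n(n-1)r^{n-2}\Big]\ge q(\sqrt t)\big[2r^n-Cr^{n-2}\big].
$$
Finally, $\cM_\nu\big(-zS_0'(\sqrt t)\big)=\frac r2q(\sqrt t)$. Choose $A$ so large that $r^n+\frac A2r\ge Cr^{n-2}+Cr^2$ for all $r\ge0$. Then $\cM_\nu S\ge\frac{\nu_0}2q(z)+r^nq(\sqrt t)$, which proves (i).

For the remaining parts, write $S_1=z\cdot\sqrt t\,q(\sqrt t)\,r^{n-1}$, and recall that $\sqrt t\,q(\sqrt t)$ tends to $0$ and is at least $ct^{-1/4}$. Part (ii) follows by differentiating \eqref{eq:S} and using \eqref{eq:q} and $r^{n-2}q(\sqrt t)\le Nq(\sqrt t)\le2D$. Part (iii) follows from the limits stated after \eqref{eq:q}. In (iv) we have $r\ge t^{1/10}$, and $n\ge25$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

In this section Assumptions~\ref{ass:B} and~\ref{ass:b} are in force. We work in the shell
$$
\cE_K:=\{(t,x):\ K\le Z(t,x)\le t^{3/5}\}.
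$$
On $\cE_K$ we have $t\ge K^{5/3}$ and $|I(1,x/t)|\le Ct^{-2/5}$. By Proposition~\ref{prop:H}, $\operatorname{dist}(x/t,\partial W)\to0$ uniformly on $\cE_K$ as $K\to\infty$. We always take $K$ so large that $x/t\in\mathcal N$. To a point $(t,x)\in\cE_K$ we attach
$$
v:=x/t,\qquad\lambda:=\lambda(v),\qquad\bar a:=\E_\lambda[a],\qquad z:=Z(t,x),
$$
and the number $\nu$ in \eqref{eq:nu}. For a step $(a,y)$ we write $t':=t-a$ and $z':=Z(t-a,x-y)$. By \eqref{eq:unif}, $c\le\bar a\le C$.

\subsection{The envelope of the exponential solutions}

\begin{lemma}\label{lem:exp}
There are $K_0$ and $C$ with the following property. Let $(t,x)\in\cE_{K_0}$, and let $G(t,z)=z+\beta S(t,z)-\gamma$, where $\beta\in\R$ and $\gamma$ is a constant with $0\le\gamma\le2Z(t,x)$. On the set $\{w\le\sqrt z\}$ we have $t'\ge t/2$, $z/2\le z'\le2z$ and $e^{z-z'}B\le CP_\lambda$. Moreover,
\begin{equation}\label{eq:exp}
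\Big|\int_{\{w\le\sqrt z\}}e^{z-z'}G(t',z')\,B(\dd a,\dd y)-G+\bar a\,\cM_\nu G\Big|\le C(1+|\beta|)\,z^{-1/3}D,
\end{equation}
where $G$, $\cM_\nu G$ and $D$ are evaluated at $(t,z)$.
\end{lemma}

\begin{proof}
Let $w\le\sqrt z\le t^{3/10}$. Set $\xi=y-av$ and $Q:=\xi\cdot D^2H^*(v)\xi$. Then $(x-y)/t'=v-\xi/t'$. For $K_0$ large, $t'\ge t/2$ and the segment from $v$ to $v-\xi/t'$ lies in $\mathcal N$. Taylor's formula gives
$$
I(t',x-y)=t'H^*(v-\xi/t')=I(t,x)-aH^*(v)-\lambda\cdot\xi+\frac{Q}{2t}+O(w^3/t^2).
$$
Therefore
\begin{equation}\label{eq:Delta}
\Delta:=z'-z=-aH^*(v)-\lambda\cdot\xi+\frac{Q/2-ka}{t}+O(w^3/t^2).
\end{equation}
We use \eqref{eq:Delta} in two ways. First, $aH^*(v)+\lambda\cdot\xi=\lambda\cdot y-H(\lambda)a$, so that
\begin{equation}\label{eq:rho}
e^{-\Delta}B=\varrho\,P_\lambda,\qquad\varrho=1+\frac{ka-Q/2}{t}+O(w^4/t^2),\qquad \varrho\le C.
\end{equation}
Second, $H^*(v)=(z-k\log t)/t$, so that
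\begin{equation}\label{eq:Delta2}
\Delta=-\lambda\cdot\xi-\frac{az}{t}+O\Big(\frac{w^2\log t}{t}\Big)=-\lambda\cdot\xi+O(w^2t^{-2/5}).
\end{equation}
In particular $|\Delta|\le Cw\le z/2$ for $K_0$ large. This proves the first assertions.

From now on the implied constants are at most $C(1+|\beta|)$. On $[t/2,t]\times[z/2,2z]$, the quantities $N$ and $D$ vary by bounded factors. Hence $G$ satisfies \eqref{eq:der} on this rectangle, with the right-hand sides evaluated at $(t,z)$. Since $z\le t$, Taylor's formula yields $G(t',z')=G+O(wN)$ and, more precisely,
$$
G(t',z')=G-aG_t+\Delta G_z+\tfrac12\Delta^2G_{zz}+O\Big(\frac{w^3D}{z}+\frac{w^2N}{t}\Big).
$$
Combining these with \eqref{eq:rho} and \eqref{eq:Delta2}, we obtain
\begin{align*}
\varrho\,G(t',z')&=\Xi+O\Big(w^4\Big[\frac Dz+\frac{D}{t^{2/5}}+\frac{N\log t}{t}\Big]\Big),\\
\Xi&:=G+\frac{ka-Q/2}{t}\,G-aG_t-\Big(\lambda\cdot\xi+\frac{az}{t}\Big)G_z+\tfrac12(\lambda\cdot\xi)^2G_{zz}.
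\end{align*}
By \eqref{eq:D}, $N\log t/t\le CDt^{-1/5}$. As $z\le t^{3/5}$, the error is $O(w^4z^{-1/3}D)$. By \eqref{eq:unif}, its $P_\lambda$-integral is $O(z^{-1/3}D)$.

The function $\Xi$ is defined for all $(a,y)$, and $\Xi=O(w^2z^{n+1})$. By \eqref{eq:unif} and \eqref{eq:D}, its integral over $\{w>\sqrt z\}$ is $O(e^{-c\sqrt z})=O(z^{-1/3}D)$. Finally, \eqref{eq:moments} and Proposition~\ref{prop:H}(iv) give
$$
\E_\lambda[\lambda\cdot\xi]=0,\qquad\E_\lambda[(\lambda\cdot\xi)^2]=2\nu\bar a,\qquad\E_\lambda[Q]=d\,\bar a .
$$
Since $k-d/2=1$, we conclude that $\E_\lambda[\Xi]=G-\bar a\,\cM_\nu G$. This proves \eqref{eq:exp}.
\end{proof}

The identity $k-d/2=1$ is what determines the coefficient of $\log t$.

\subsection{Upper estimates}

We prove part (i) of Theorem~\ref{thm:main}. Any admissible $\omega$ may be used here, for instance $\omega=0$. Let $G^+:=z+S$. Take $T\ge1$ so large that $AS_0'(\sqrt T)\le1/2$. Then
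\begin{equation}\label{eq:Gplus}
\frac z2+S_1\le G^+(t,z)\le Cz^n\qquad(t\ge T,\ z\ge1),
\end{equation}
with $C$ independent of $T$. Define
$$
\overline b(t,x):=\begin{cases}
e^{-Z(t,x)}\,G^+\big(t,\max\{Z(t,x),1\}\big),&t\ge T,\\
e^{-I(t,x)},&0\le t<T,\\
0,&t<0.
\end{cases}
$$
We claim that, for suitable $K$ and $T$,
\begin{equation}\label{eq:super}
\overline b\ge b_0+B*\overline b\qquad\text{on }\cE_K\cap\{t\ge2T\}.
\end{equation}

Fix such a point $(t,x)$. By Lemmas~\ref{lem:exp} and~\ref{lem:S}(i),
\begin{equation}\label{eq:near}
e^z\int_{\{w\le\sqrt z\}}\overline b(t',x-y)\,B(\dd a,\dd y)\le G^+(t,z)-\bar ac_1D+Cz^{-1/3}D .
\end{equation}
For the long steps we use \eqref{eq:I}, which gives
$$I(t',x-y)\ge I(t,x)-\lambda\cdot y+H(\lambda)a .$$
If $t'\ge T$, then $t/t'\le w$, and $z'\le z+Cw$ because $I$ is Lipschitz. If $0\le t'<T$, then $t\le2a\le 2w$. In both cases,
$$
e^z\,\overline b(t',x-y)\le Cw^k(z+w)^ne^{\lambda\cdot y-H(\lambda)a},
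$$
with $C$ independent of $K$ and $T$. By \eqref{eq:unif} and \eqref{eq:D},
\begin{equation}\label{eq:far}
e^z\int_{\{w>\sqrt z\}}\overline b(t',x-y)\,B(\dd a,\dd y)\le Ce^{-c\sqrt z}\le Cz^{-1/3}D .
\end{equation}
Choose $K$ so that the error terms in \eqref{eq:near} and \eqref{eq:far} add up to at most $\bar ac_1D/2$. Next, $e^zb_0\le Mt^ke^{-\eta t}$ and $D\ge ct^{-3/4}$. So we can choose $T$ such that $e^zb_0\le\bar ac_1D/2$. This proves \eqref{eq:super}.

At all other points $b\le C_*\overline b$, for some constant $C_*\ge1$:
\begin{itemize}
\item If $0\le t\le2T$, this follows from Lemma~\ref{lem:crude} and \eqref{eq:Gplus}.
\item If $t\ge2T$ and $z\le K$, then $\overline b\ge e^{-K}/2$ while $b\le M$.
\item If $t\ge 2T$ and $z\ge t^{3/5}$, then $\overline b\ge ct^{k+1}e^{-z}=cte^{-I}$ by Lemma~\ref{lem:S}(iv), and Lemma~\ref{lem:crude} applies.
\end{itemize}
Since $b\le b_0+B*b$, the function $b-C_*\overline b$ satisfies the hypotheses of Lemma~\ref{lem:comp}. Thus $b\le C_*\overline b$ everywhere. For $t\ge T$, the estimates \eqref{eq:upper} now follow from Lemma~\ref{lem:S}(iii) and $b\le M$. For $0\le t\le T$ we have $b\le\min\{M,Ce^{-I}\}$. This completes the proof of (i), and it also gives
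\begin{equation}\label{eq:upper2}
b(s,x)\le C(1+s)^{-k/2}e^{-I(s,x)/2}\qquad\text{for all }s\ge0,\ x\in\R^d .
\end{equation}

\subsection{Crowding ahead of the front}

\begin{lemma}\label{lem:small}
There are $c_0\in(0,1]$, depending only on $H$ and $\Lambda$, and $K_1$ such that the following holds. For $(t,x)\in\cE_{K_1}$, the number $R=c_0z$ satisfies $1\le R\le t$ and \eqref{eq:small}. If $c^*(e)>0$ for every $e$, it also satisfies \eqref{eq:small2}.
\end{lemma}

\begin{proof}
Let $0\le s\le t$ and $|x'-x|\le R$. By \eqref{eq:I},
$$
I(s,x')\ge I(t,x)-|\lambda|R+H(\lambda)(t-s).
$$
Also $t\le(1+s)(1+t-s)$. So \eqref{eq:upper2} gives
\begin{equation}\label{eq:past}
b(s,x')\le C(1+t-s)^{k/2}\exp\Big\{-\tfrac12\big[z-|\lambda|R+H(\lambda)(t-s)\big]\Big\}.
\end{equation}
For $t-s\le R$ the right-hand side is at most $Ce^{-z/2+C_1R}$, where
$$C_1:=k+\max_{\lambda\in\Lambda}\big(|\lambda|+|H(\lambda)|\big).$$
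With $c_0:=1/(4C_1+4)$, this is $Ce^{-z/4}e^{-R}$. Hence \eqref{eq:small} holds if $K_1$ is large.

If $c^*>0$, then $H>0$ on $\Sigma$. So $H(\lambda)\ge c$ on $\cE_{K_1}$ for $K_1$ large. Integrating \eqref{eq:past} in $s$ gives the same bound for $\int_0^tb(s,x')\dd s$, which proves \eqref{eq:small2}.
\end{proof}

Under Assumption~\ref{ass:crowd}, Lemma~\ref{lem:small} shows that
\begin{equation}\label{eq:weak}
1-\theta(t,x,a,y)\le w^m\omega(c_0z)\qquad\text{for }(t,x)\in\cE_{K_1}\text{ and all }(a,y).
\end{equation}
This is the only consequence of that assumption that we need.

\subsection{A compactly supported subsolution}

\begin{proposition}\label{prop:lower}
Let Assumptions~\ref{ass:B} and~\ref{ass:b} hold. Suppose that \eqref{eq:weak} holds for some $m\ge0$, $c_0\in(0,1]$, $K_1$ and admissible $\omega$. Then the lower estimate \eqref{eq:lower} holds.
\end{proposition}

\begin{proof}
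Construct $q$ and $S$ from this $\omega$. Let $K\ge\max\{K_0,K_1,1/c_0\}$ and $\beta\ge1$, and set
$$
G^-(t,z):=z-2K-\beta S(t,z).
$$
Take $T$ so large that $\beta AS_0'(\sqrt T)\le1$. Then
\begin{equation}\label{eq:Gminus}
G^-\le2z-2K-\beta S_1\qquad(t\ge T,\ z>0).
\end{equation}
Define
$$
\underline b(t,x):=\begin{cases}
e^{-Z(t,x)}\max\big\{G^-(t,Z(t,x)),0\big\},&t\ge T,\ Z(t,x)>0,\\
0,&\text{otherwise}.
\end{cases}
$$
By \eqref{eq:Gminus} and Lemma~\ref{lem:S}(iv), $\underline b$ vanishes outside $\cE_K$ if $T$ is large. In particular, it has compact support at each time. We claim that, for suitable $K$, $\beta$ and $T$,
\begin{equation}\label{eq:sub}
\underline b(t,x)\le\int_{\{w\le\sqrt z\}}\theta(t,x,a,y)\,\underline b(t',x-y)\,B(\dd a,\dd y)\qquad\text{if }t\ge2T\text{ and }\underline b(t,x)>0 .
\end{equation}

On $\{w\le\sqrt z\}$ we have $t'\ge T$ and $z/2\le z'\le 2z$. Hence
$$
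G^-(t',z')\le e^{z'}\underline b(t',x-y)\le4z .
$$
Moreover, $\cM_\nu G^-=2K/t-\beta\cM_\nu S$. Lemmas~\ref{lem:exp} and~\ref{lem:S}(i) give
$$
e^z\int_{\{w\le\sqrt z\}}\underline b(t',x-y)\,B(\dd a,\dd y)\ge G^-(t,z)+\bar a\Big(\beta c_1D-\frac{2K}{t}\Big)-C_2\beta z^{-1/3}D .
$$
The loss due to crowding is estimated by \eqref{eq:weak}, the bound $e^{z-z'}B\le CP_\lambda$ and \eqref{eq:q}:
$$
e^z\int_{\{w\le\sqrt z\}}(1-\theta)\,\underline b(t',x-y)\,B(\dd a,\dd y)\le Cz\,\omega(c_0z)\,\E_\lambda[w^m]\le Cq(c_0z)\le C_3D .
$$
The constants $C_2$ and $C_3$ do not depend on $K$, $\beta$ or $T$. We first choose $K$ so that $C_2K^{-1/3}\le\bar ac_1/4$, and $\beta$ so that $C_3\le\bar a\beta c_1/4$, for all values of $\bar a$. Since $D\ge ct^{-3/4}$, we can then choose $T$ so that $2K/t\le\beta c_1D/2$. Subtracting the two estimates proves \eqref{eq:sub}.

Increase $T$ so that the compact set $\cE_K\cap\{T\le t\le2T\}$ lies in the set of Lemma~\ref{lem:pos}. Then there is $\kappa>0$ such that $\kappa\underline b\le b$ for $t\le2T$. Let $\psi:=\kappa\underline b-b$. At a point where $\psi>0$, we have $t>2T$ and $\underline b>0$. There, \eqref{Pb} and \eqref{eq:sub} yield
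$$
\psi(t,x)\le\int_{\{w\le\sqrt z\}}\theta\,\psi(t',x-y)\,B(\dd a,\dd y)\le(B*\psi_+)(t,x).
$$
By Lemma~\ref{lem:comp}, $b\ge\kappa\underline b$ everywhere. By Lemma~\ref{lem:S}(iii), there is $K'\ge\sqrt T$ such that $G^-(t,z)\ge z/2$ for $K'\le z\le\sqrt t$. This gives \eqref{eq:lower}, with $K'$ in place of $K$.
\end{proof}

\subsection{Position of the front}

Part (ii) of Theorem~\ref{thm:main} follows from \eqref{eq:weak} and Proposition~\ref{prop:lower}. To prove (iii), fix a unit vector $e$, and let $\lambda=\rho^*(e)e$ and $v=\nabla H(\lambda)$.

If $t\ge1$ and $b(t,x)\ge\delta$, then $Z(t,x)\le2\log(C/\delta)$ by \eqref{eq:upper}. Since
$$Z(t,x)\ge\rho^*(e)\big(x\cdot e-c^*(e)t\big)+k\log t,$$
we get the upper bound in \eqref{eq:front}.

For the lower bound, let $K$ and $C$ be as in (ii), and consider
$$
x_t:=tv+\frac{K+1-k\log t}{\rho^*(e)}\,e .
$$
We have $v\cdot e=c^*(e)$, $H^*(v)=0$ and $\nabla H^*(v)=\lambda$. Hence $Z(t,x_t)=K+1+O((\log t)^2/t)$, uniformly in $e$. By \eqref{eq:lower}, $b(t,x_t)\ge\delta_0:=C^{-1}Ke^{-K-2}$ for large $t$. This proves \eqref{eq:front} and completes the proof of the theorem. \qed

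\section{Examples}\label{sec:ex}

In each example below, the formulas define $\theta$ for $a\le t$, and we put $\theta=1$ for $a>t$. The first is the Bolker-Pacala equation \cite{BP}, also called the doubly nonlocal Fisher-KPP equation. It has no regularizing effect. We impose no inequality between its two kernels, so in general it has no comparison principle \cite{FKT}.

\begin{example}\label{ex:BP}
Consider
\begin{equation}\label{eq:BP}
u_t=J*u-\mu u-u\,(\phi*u),\qquad t>0,\ x\in\R^d .
\end{equation}
Assume that $J\ge0$, that $J(y)e^{\ell|y|}$ is bounded for every $\ell$, that $\int_{\{y\cdot e>0\}}J>0$ for every $e$, and that $\int J>\mu>0$. Assume that $\phi\ge0$ is bounded below by a positive constant near the origin, and that $\int(1+|y|^2)\phi(y)\dd y<\infty$. Let $u(0,\cdot)\ge0$ be continuous, compactly supported and not identically zero. Then the conclusions of Theorem~\ref{thm:main} hold for $u$, with
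$$
H(\lambda)=\int J(y)e^{\lambda\cdot y}\dd y-\mu .
$$
\end{example}

\begin{proof}
We first check that $u$ is bounded. Let $\phi\ge c$ on $\{|y|\le2r_0\}$, and set $U(t,x):=\int_{|x'-x|\le r_0}u(t,x')\dd x'$. Then $U_t\le J*U-cU^2$. The corresponding equation is order preserving and has large constant supersolutions, so $U$ is bounded. By the decay of $J$, the function $J*u$ is bounded. Thus $u_t\le C-\mu u$, and $u$ is bounded.

By Duhamel's formula, $b=u$ solves \eqref{Pb} with
$$
B=e^{-\mu a}J(y)\,\dd a\,\dd y,\qquad\theta=\exp\Big\{-\int_{t-a}^t(\phi*u)(s,x)\,\dd s\Big\},
$$
and $e^{-Ct}u(0,x)\le b_0(t,x)\le e^{-\mu t}u(0,x)$. Here $\mathcal L(s,\lambda)=(H(\lambda)+\mu)/(s+\mu)$ for $s>-\mu$. Also $H(\rho e)/\rho\to\infty$ as $\rho\to0$ and as $\rho\to\infty$. So Assumption~\ref{ass:B} holds with $\mathcal I=\R^d$. Assumption~\ref{ass:b} holds because $\theta\ge e^{-Ca}$ and $\min_\Lambda H>-\mu$.

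Suppose that \eqref{eq:small} holds. If $a\le R$, then
$$1-\theta\le Ca\Big(e^{-R}+\int_{|y|>R}\phi\Big).$$
If $a>R$, then $1-\theta\le a^3R^{-3}$. This gives \eqref{eq:crowd} with $m=3$ and
$$
\omega(R)=C\Big((1+R)^{-3}+\int_{|y|>R}\phi(y)\,\dd y\Big).
$$
This function is admissible because $\phi$ has a finite second moment.
\end{proof}

The second example contains the non-cooperative KPP systems whose spreading speed was determined by Girardin \cite{Girardin}. The diffusion rates need not be equal.

\begin{example}\label{ex:system}
Consider the finite system
\begin{equation}\label{eq:system}
\partial_tu_i=\sigma_i\Delta u_i+\sum_jL_{ij}u_j-V_iu_i,\qquad V_i:=\sum_j\phi_{ij}*u_j,\qquad x\in\R^d .
\end{equation}
Assume that $\sigma_i>0$, and that $L$ is irreducible, with nonnegative off-diagonal entries and a positive Perron eigenvalue. Let the $\phi_{ij}$ be finite nonnegative measures with finite second moments. Let $u$ be a bounded nonnegative solution whose initial value is continuous, compactly supported and not identically zero. Then the conclusions of Theorem~\ref{thm:main} hold for every component $u_i$, where $H(\lambda)$ is the Perron eigenvalue of $|\lambda|^2\operatorname{diag}(\sigma_j)+L$.
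\end{example}

Boundedness follows from the maximum principle if each $\phi_{ii}$ has an atom at the origin. For a single equation on the line, it holds if $\phi$ has a density that is bounded below near the origin \cite{HR}. In that case Example~\ref{ex:system} gives the front position of \cite{BHR}, with a finite second moment in place of the decay $|y|^{-r}$, $r>3$.

\begin{proof}
We use the classical reduction of a multitype process to a single type, by following a lineage until it returns to that type. Choose $\kappa>0$ so that $\widetilde L:=L+\kappa\,\mathrm{Id}$ has a positive diagonal, and set
$$
\mathcal K_{jl}(a,y):=\widetilde L_{jl}\,e^{-\kappa a}(4\pi\sigma_ja)^{-d/2}e^{-|y|^2/(4\sigma_ja)}.
$$
The Duhamel and Feynman-Kac formulas give
\begin{equation}\label{eq:multi}
u_j(t,x)=f_j(t,x)+\sum_l\int_0^t\!\!\int\vartheta_j(t,x,a,y)\,\mathcal K_{jl}(a,y)\,u_l(t-a,x-y)\,\dd y\,\dd a .
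\end{equation}
Here $\vartheta_j$ is the expectation of $\exp\{-\int_0^aV_j(t-s,X_s)\dd s\}$, where $X$ is a Brownian bridge with diffusivity $\sigma_j$ from $x$ to $x-y$. The function $f_j$ lies between $e^{-Ct}e^{t\sigma_j\Delta}u_j(0,\cdot)$ and $e^{-\kappa t}e^{t\sigma_j\Delta}u_j(0,\cdot)$.

The Laplace transform of $\mathcal K_{jl}$ is
$$\widehat{\mathcal K}_{jl}(s,\lambda)=\frac{\widetilde L_{jl}}{s+\kappa-\sigma_j|\lambda|^2}.$$
Let $\varphi$ be a positive eigenvector for $H(\lambda)$. At $s=H(\lambda)$ the denominators are positive, and $\widehat{\mathcal K}_{jl}\varphi_l/\varphi_j$ is an irreducible stochastic matrix. Fix $i$. The matrix obtained from $\widehat{\mathcal K}$ by deleting row and column $i$ therefore has spectral radius less than $1$, at $(H(\lambda),\lambda)$ and nearby.

In the equation \eqref{eq:multi} for $u_i$, substitute \eqref{eq:multi} repeatedly for all the other components. The remainder tends to $0$, by the spectral bound at $\lambda=0$ and the boundedness of $u$. We obtain \eqref{Pb} for $b=u_i$, with
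$$
B=\sum_{p\ge0}\ \sum_{j_1,\dots,j_p\ne i}\mathcal K_{ij_1}*\mathcal K_{j_1j_2}*\cdots*\mathcal K_{j_pi},
$$
where the term $p=0$ is $\mathcal K_{ii}$. Then $\mathcal L(H(\lambda),\lambda)$ is the probability that an irreducible finite Markov chain returns to $i$, which is $1$. The spectral bound shows that $\mathcal L$ is finite nearby. Since $H(\lambda)\ge H(0)+|\lambda|^2\min_j\sigma_j$, Assumption~\ref{ass:B} holds with $\mathcal I=\R^d$.

For small $\eta>0$ and all $\lambda\in\Lambda$ we have $f_j\le Ce^{(H(\lambda)-\eta)t-\lambda\cdot x}$. The spectral bound at $(H(\lambda)-\eta,\lambda)$ gives the same estimate for $b_0$. Irreducibility shows that $b_0$ is not almost everywhere zero.

The factor $\theta$ is an average, over sequences of types $j(s)$ and their switching times, of the expectation of $\exp\{-\int_0^aV_{j(s)}(t-s,X_s)\dd s\}$. Here $X$ is a time-changed Brownian bridge from $x$ to $x-y$, whose total variance parameter is at most $Ca$. In particular $e^{-Ca}\le\theta\le1$, and Assumption~\ref{ass:b} holds.

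Thus Theorem~\ref{thm:main}(i) and Lemma~\ref{lem:small} apply to every component, with the same $Z$ and $c_0$. For $(t,x)\in\cE_{K_1}$ with $K_1$ large, all components satisfy \eqref{eq:small} with $R=c_0z$. The bridge leaves the ball of radius $R/2$ around $x$ with probability at most $Cw^3R^{-3}$. If it stays in this ball and $a\le R$, then along it
$$
V_j\le Ce^{-R}+C\sum_l\phi_{jl}(\{|y|>R/2\}).
$$
The case $a>R$ is treated as in Example~\ref{ex:BP}. Hence \eqref{eq:weak} holds with $m=3$ and the admissible function
$$\omega(R)=C(1+R)^{-3}+C\sum_{j,l}\phi_{jl}(\{|y|>R/2\}).$$
Proposition~\ref{prop:lower} gives part (ii) of the theorem, and part (iii) follows as before.
\end{proof}

The last example is an epidemic structured by the age of infection. With permanent immunity it is the model of \cite{Diekmann,Thieme}, in which the cumulative incidence solves a monotone equation. This reduction is lost when immunity wanes. The conclusion below concerns the incidence itself.

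\begin{example}\label{ex:SIRS}
Let $\Pi\in C^1([0,\infty))$ be nonnegative and nonincreasing, with $\Pi(0)=1$. It is the probability that a host infected a time $a$ ago is not yet susceptible again. Let $B$ satisfy Assumption~\ref{ass:B}, with $B\le\Pi(a)J(y)\,\dd a\,\dd y$ for some $J\in L^1(\R^d)$. Let $F_0\ge0$ be continuous on $[0,\infty)\times\R^d$, compactly supported and not identically zero. Let the incidence $b\ge0$ be bounded on bounded time intervals and solve
\begin{equation}\label{eq:SIRS}
b=\mathcal S\,(F_0+B*b),\qquad\mathcal S(t,x)=1-\int_0^t\Pi(a)\,b(t-a,x)\,\dd a .
\end{equation}
Suppose that $c^*(e)>0$ for every $e$, or that $\int_0^\infty a^2\Pi(a)\dd a<\infty$. Then the conclusions of Theorem~\ref{thm:main} hold for $b$.
\end{example}

\begin{proof}
Set $F:=F_0+B*b$. Since $\Pi'\le0$, we have $\mathcal S_t\ge-F\mathcal S$, and so $\exp\{-\int_0^tF\}\le\mathcal S\le1$. Therefore
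$$F\le\sup F_0+J*(1-\mathcal S)\le\sup F_0+\|J\|_{L^1}.$$
Assumption~\ref{ass:b} holds with $\theta=\mathcal S$ and $b_0=\mathcal SF_0$.

Under \eqref{eq:small2} we have $1-\mathcal S\le e^{-R}$. This proves Assumption~\ref{ass:crowd} when $c^*>0$. Under \eqref{eq:small} alone,
$$1-\mathcal S\le Re^{-R}+M\int_R^\infty\Pi(a)\,\dd a .$$
The right-hand side has an admissible majorant when $\int_0^\infty a^2\Pi(a)\dd a<\infty$.
\end{proof}

\begin{small}
\begin{thebibliography}{99}

\bibitem{Aidekon} E. A\"id\'ekon, Convergence in law of the minimum of a branching random walk, \emph{Ann. Probab.} 41 (2013), 1362--1426.

\bibitem{AW} D. G. Aronson and H. F. Weinberger, Multidimensional nonlinear diffusion arising in population genetics, \emph{Adv. Math.} 30 (1978), 33--76.

\bibitem{AS} M. Avery and A. Scheel, Universal selection of pulled fronts, \emph{Comm. Amer. Math. Soc.} 2 (2022), 172--231.

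\bibitem{BFRZ} C. Besse, G. Faye, J.-M. Roquejoffre and M. Zhang, The logarithmic Bramson correction for Fisher-KPP equations on the lattice $\mathbb Z$, \emph{Trans. Amer. Math. Soc.} 376 (2023), 8553--8619.

\bibitem{BZ} J. Blanchet and Z. Zhang, Tightness analysis of first passage times of $d$-dimensional branching random walk, preprint, 2024.

\bibitem{BP} B. Bolker and S. W. Pacala, Using moment equations to understand stochastically driven spatial pattern formation in ecological systems, \emph{Theor. Popul. Biol.} 52 (1997), 179--197.

\bibitem{BMD} F. van den Bosch, J. A. J. Metz and O. Diekmann, The velocity of spatial population expansion, \emph{J. Math. Biol.} 28 (1990), 529--565.

\bibitem{BHRtoads} E. Bouin, C. Henderson and L. Ryzhik, The Bramson logarithmic delay in the cane toads equations, \emph{Quart. Appl. Math.} 75 (2017), 599--634.

\bibitem{BHR} E. Bouin, C. Henderson and L. Ryzhik, The Bramson delay in the non-local Fisher-KPP equation, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 37 (2020), 51--77.

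\bibitem{Bramson} M. Bramson, Convergence of solutions of the Kolmogorov equation to travelling waves, \emph{Mem. Amer. Math. Soc.} 44 (1983), no. 285.

\bibitem{Daniels} H. E. Daniels, Saddlepoint approximations in statistics, \emph{Ann. Math. Statist.} 25 (1954), 631--650.

\bibitem{Diekmann} O. Diekmann, Run for your life. A note on the asymptotic speed of propagation of an epidemic, \emph{J. Differential Equations} 33 (1979), 58--73.

\bibitem{EvS} U. Ebert and W. van Saarloos, Front propagation into unstable states: universal algebraic convergence towards uniformly translating pulled fronts, \emph{Phys. D} 146 (2000), 1--99.

\bibitem{FRZ} G. Faye, J.-M. Roquejoffre and M. Zhang, Sharp asymptotics for a transport model with a nonlocal condition of the Fisher-KPP type at the boundary, arXiv:2609.03869, 2026.

\bibitem{FKT} D. Finkelshtein, Y. Kondratiev and P. Tkachov, Doubly nonlocal Fisher-KPP equation: front propagation, \emph{Appl. Anal.} 100 (2021), 1373--1396.

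\bibitem{Gartner} J. G\"artner, Location of wave fronts for the multi-dimensional K-P-P equation and Brownian first exit densities, \emph{Math. Nachr.} 105 (1982), 317--351.

\bibitem{Girardin} L. Girardin, Non-cooperative Fisher-KPP systems: traveling waves and long-time behavior, \emph{Nonlinearity} 31 (2018), 108--164.

\bibitem{Graham} C. Graham, The Bramson correction for integro-differential Fisher-KPP equations, \emph{Commun. Math. Sci.} 20 (2022), 563--596.

\bibitem{HNRR} F. Hamel, J. Nolen, J.-M. Roquejoffre and L. Ryzhik, A short proof of the logarithmic Bramson correction in Fisher-KPP equations, \emph{Netw. Heterog. Media} 8 (2013), 275--289.

\bibitem{HR} F. Hamel and L. Ryzhik, On the nonlocal Fisher-KPP equation: steady states, spreading speed and global bounds, \emph{Nonlinearity} 27 (2014), 2735--2753.

\bibitem{JZ} Z. Jin and T. Zhou, Spreading speeds for nonlocal Fisher-KPP equations with time-dependent asymmetric kernels, arXiv:2606.15226, 2026.

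\bibitem{NRR} J. Nolen, J.-M. Roquejoffre and L. Ryzhik, Convergence to a single wave in the Fisher-KPP equation, \emph{Chin. Ann. Math. Ser. B} 38 (2017), 629--646.

\bibitem{Penington} S. Penington, The spreading speed of solutions of the non-local Fisher-KPP equation, \emph{J. Funct. Anal.} 275 (2018), 3259--3302.

\bibitem{Roquejoffre} J.-M. Roquejoffre, \emph{The Dynamics of Front Propagation in Nonlocal Reaction-Diffusion Equations}, Springer, 2024.

\bibitem{Thieme} H. R. Thieme, Asymptotic estimates of the solutions of nonlinear integral equations and asymptotic speeds for the spread of populations, \emph{J. Reine Angew. Math.} 306 (1979), 94--121.

\end{thebibliography}
\end{small}

\end{document}
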